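# Survival Model Construction Without Smoothness: Higher-Order Residuals and Exact Bounds for Cumulative Effects

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**: Graphical methods for building non-proportional hazards models rely on a residual process to trace the cumulative regression effect. We determine when this effect can be recovered and how accurately. We introduce Schoenfeld residuals of higher order, each computed from one risk set with no fitting or smoothing. For a continuous covariate, residuals of order about $\log n/\log\log n$ give a process whose drift is the cumulative effect. Its confidence bands are valid uniformly over all bounded measurable effects. We then obtain the exact local minimax variance for effects of bounded $q$-variation, for every $q>1$. It is the classical efficiency bound for $q\le4$, an integrated Bhattacharyya bound of order $k$ for $2k<q\le 2k+2$, and an integrated Fisher information of the covariate law for $q=\infty$. We also obtain rates when root-$n$ estimation is impossible. These are $\log n/(\sqrt n\log\log n)$ for a uniform covariate with an unrestricted effect, and $n^{-d/q+o(1)}$ for a covariate with $d$ levels when $q>2d$.

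*Key words*: Bhattacharyya bounds; Goodness of fit; Minimax estimation; Non-proportional hazards; Schoenfeld residuals; Time-varying coefficient.

## 1. INTRODUCTION

### 1.1 Motivation

The effect of a prognostic factor often changes during follow-up, and the analyst rarely knows how. Chauvel and O'Quigley (2014) proposed to read the answer from a plot. Standardized residuals are cumulated over the ranks of the failure times, and the drift of this process is taken as the cumulative effect $\int\beta$. An $R^2$ coefficient then chooses among the shapes that the plot suggests. Nothing is fitted or smoothed before the plot is drawn.

Their identification of the drift uses a homoscedasticity condition. The covariance of the exponentially tilted risk set must have the same limit for all coefficients in an open set. Only a Gaussian law has a cumulant generating function with constant Hessian, so the condition excludes every bounded covariate. Without it, the drift is a nonlinear distortion of the effect.

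Two questions therefore remain. Can the cumulative effect be recovered with no assumption on its shape? What is the best possible accuracy, and how does it depend on the regularity of the effect? We answer both for bounded covariates, with no smoothness assumed for the baseline hazard or the censoring.

### 1.2 Background

Grambsch and Therneau (1994) showed that the scaled residuals of Schoenfeld (1982) estimate a time-varying coefficient to first order. Winnett and Sasieni (2003) improved the approximation by iterated smoothing, and Xu and O'Quigley (2000) studied an approximation to the average effect. Root-$n$ estimators of the coefficient integrated over calendar time were given by Murphy and Sen (1991), Martinussen, Scheike and Skovgaard (2002) and Tian, Zucker and Wei (2005). The second of these papers obtains efficiency and underlies the tests of Scheike and Martinussen (2004). These estimators use sieves or kernels and require a smooth coefficient. To our knowledge, neither the necessary smoothness nor the optimal variance at low smoothness has been determined.

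For nonlinear integral functionals in other models, smoothness $1/4$ is the familiar threshold below which the root-$n$ rate is lost (Bickel and Ritov, 1988; Birgé and Massart, 1995). Mies (2023) obtains root-$n$ estimation of integrated time series parameters under variation conditions, by linearizing around a predictable pilot. Robins and Ritov (1997) showed that the root-$n$ rate can be uniformly attainable when the efficiency bound is not. In our problem, smoothness $1/4$ corresponds to $q=4$ and is the first of infinitely many thresholds.

Several of our tools are borrowed. The equations defining our residuals are those of score estimation (D. D. Cox, 1985; Hyvärinen, 2005), and the same integration by parts underlies average derivative estimation (Härdle and Stoker, 1989). The associated information numbers appear in Bhattacharyya (1946) and Jarrett (1984). Waterman and Lindsay (1996) used Bhattacharyya scores to reduce nuisance bias, and Robins et al. (2008) developed bias correction by $U$-statistics. Polynomial approximation paired with moment-matching priors follows Lepski, Nemirovski and Spokoiny (1999). Aronow and Lopatto (2026) show that a rough design density can change a minimax exponent, a role played here by the baseline hazard.

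Section 2 constructs the process and its confidence band. Section 3 treats model choice and gives the minimax results, of which Theorem 3 is the main one. Section 4 contains examples. All proofs are in the appendices.

### 1.3 Notation

We observe $n$ independent copies of $(X,\delta,Z)$, where $X=\min(T,C)$, $\delta=1\{T\le C\}$ and $Z\in\mathbb R^p$. The failure time $T$ and the censoring time $C\le\tau$ are independent given $Z$. The law of $Z$ is $Q$, with support $\mathcal S$. The observed failure times are $t_1<t_2<\cdots$, their counting process is $\bar N(t)$, and $\xi_j$ is the covariate of the subject who fails at $t_j$. Put $Y_i(t)=1\{X_i\ge t\}$ and $F(t)=\Pr(X\le t,\delta=1)$.

For a law $H$, write $H[a]=\int a\,dH$, and let $H^b(dz)=e^{b^Tz}H(dz)/H[e^{b^Tz}]$ be its tilt. Let $H_t$ be the law of $Z$ given $X\ge t$. Let $\hat H_t$ be the empirical law of the risk set, taken to be $Q$ if that set is empty.

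The polynomials of degree at most $k$ form the space $\Pi_k$. We write $\partial=\partial/\partial z_1$ and $\ell_n=\log n/\log\log n$. The Euclidean norm is $|\cdot|$, the $L^s$ norm of a random variable is $\|\cdot\|_s$, and $\mathbb W$ is a standard Brownian motion. The symbol $\lesssim$ means inequality up to a constant independent of $n$ and of the model within the class considered.

## 2. MODEL-BASED RESIDUAL PROCESSES

The model specifies the conditional cumulative hazard
$$\Lambda(t\mid z)=\int_0^t\exp\{\beta(s)^Tz\}\,d\Lambda_0(s).$$
We study the first coefficient $\beta_1$. The other coefficients are also unknown functions of time. Assumptions A and B hold throughout, and C is used only where stated.

**A.** (Design). The law of $(Z,C)$ is fixed, $|Z|\le1$, $\operatorname{Cov}(Z)$ is nonsingular, and $\Pr(C=\tau\mid Z)$ is bounded away from zero.

**B.** (Boundedness). The function $\beta$ is measurable with $\sup|\beta|\le K$, and $\Lambda_0$ is continuous with $1/K\le\Lambda_0(\tau)\le K$. We denote the class of these models by $\mathcal M$.

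**C.** (Continuous covariate). We have $Z=(Z',Z'')$, where $Z'$ contains the first coordinate and has a Lebesgue density given $Z''$. The part $Z''$ takes finitely many values or is absent.

Our estimators do not use the law of $(Z,C)$. Our lower bounds hold even when it is known.

### 2.1 Time Scale

On the rank scale of Chauvel and O'Quigley (2014), each failure advances time by one step. With steps of length $1/n$, the cumulative effect is
$$B(t)=\frac1n\sum_{t_j\le t}\beta_1(t_j).$$
Plotted against $\bar N(t)/n$, it has slope $\beta_1$, and the plot is unchanged by increasing transformations of time. The ratio $nB(\tau)/\bar N(\tau)$ is the average effect over the observed failures.

Put $P_t=H_t^{\beta(t)}$ and $\hat P_t=\hat H_t^{\beta(t)}$. Let $\mathcal G_j$ be generated by all the pairs $(Z_i,C_i)$, the times and labels of the first $j-1$ failures, and $t_j$. We use two standard consequences of the model.

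* **(F1)** Given $\mathcal G_j$, the law of $\xi_j$ is $\hat P_{t_j}$.
* **(F2)** Given $\mathcal T=\sigma(X_i,\delta_i:i\le n)$, the $\xi_j$ are independent with laws $P_{t_j}$.

The first is the basis of the partial likelihood (D. R. Cox, 1972). The second follows from Bayes' formula and the independence of subjects.

### 2.2 Residuals of Higher Order

**Definition 1.** For a law $H$ on the unit ball, a *residual of order $k$* is a polynomial $w=w_k(\cdot\,;H)\in\Pi_k$ such that
$$H[wa]=H[\partial a]\qquad\text{for all }a\in\Pi_k. \tag{1}$$
The *information of order $k$* is
$$I_k(H)=\sup\{H[\partial a]^2:a\in\Pi_k,\ H[a^2]\le1\},\qquad I_\infty(H)=\sup_k I_k(H).$$

The linear system (1) is solvable exactly when $I_k(H)<\infty$. The solution is then unique on the support of $H$, with $H[w]=0$ and $H[w^2]=I_k(H)\ge1$. If $\mathbf v$ is the vector of monomials and its Gram matrix is invertible, then
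$$w_k(z;H)=\mathbf v(z)^T\,H[\mathbf v\mathbf v^T]^{-1}H[\partial\mathbf v]. \tag{2}$$

For $k=1$, the value $w_1(\xi_j;\hat H_{t_j})$ is the first coordinate of the scaled Schoenfeld residual at $\beta=0$. The derivatives of $b\mapsto dH^b/dH$ at zero, up to order $k$, span $\Pi_k$. Hence $I_k(H)$ is the Bhattacharyya bound of order $k$ for estimating $b_1$ from one draw.

**Proposition 1.** *If $I_k(H)<\infty$, then for every $b$,*
$$\big|H^b[w_k(\cdot\,;H)]-b_1\big|\le e^{2|b|}\{1+I_k(H)^{1/2}\}\frac{|b|^{k+1}}{k!}.$$

By (F1), a single failure thus gives an almost unbiased estimate of $\beta_1(t_j)$, without borrowing from neighbouring times.

### 2.3 The Cumulative Residual Process

**Definition 2.** Fix $\omega>1/2$ and put $k_n=\lceil\omega\ell_n\rceil$. Let $W_j=w_{k_n}(\xi_j;\hat H_{t_j})$, replaced by zero if it is undefined or exceeds $n$ in modulus. The cumulative residual process is
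$$\hat B(t)=\frac1n\sum_{t_j\le t}W_j.$$

Define
$$s_n^2=\int_0^\tau\operatorname{Var}_{P_t}\{w_{k_n}(\cdot\,;H_t)\}\,dF(t),\qquad \Sigma_k(t)=\int_0^tI_k(P_s)\,dF(s),\quad 1\le k\le\infty.$$

**Theorem 1.** *Assume C. Statements (i) and (ii) hold uniformly over $\mathcal M$.*

*(i) We have $1\lesssim s_n^2\le n^{o(1)}$ and $nE\{\hat B(\tau)-B(\tau)\}^2=s_n^2\{1+o(1)\}$.*

*(ii) The variable $\sqrt n\,s_n^{-1}\sup_{t\le\tau}|\hat B(t)-B(t)|$ converges in law to $\sup_{[0,1]}|\mathbb W|$.*

*(iii) In any fixed model with $\Sigma_\infty(\tau)<\infty$, we have $s_n^2\to\Sigma_\infty(\tau)$, and $\sqrt n(\hat B-B)$ converges in law to $\mathbb W\circ\Sigma_\infty$ in $D[0,\tau]$.*

Let $\bar W$ be the mean of the $W_j$, and put $\hat s^2=n^{-1}\sum_j(W_j-\bar W)^2$. Let $z_\alpha$ be the upper $\alpha$ quantile of $\sup_{[0,1]}|\mathbb W|$.

**Corollary 1.** *Under C,*
$$\liminf_n\ \inf_{\mathcal M}\ \Pr\Big\{\sup_{t\le\tau}|\hat B(t)-B(t)|\le z_\alpha\hat s/\sqrt n\Big\}\ge1-\alpha.$$
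*The coverage tends to $1-\alpha$ when $\beta_1$ is constant.*

To check proportional hazards for the first covariate, plot the band against $\bar N(t)/n$ and reject if it contains no line through the origin. The asymptotic level is at most $\alpha$, however the effects of the other covariates vary.

## 3. FIT, PREDICTION AND THEIR LIMITS

### 3.1 Choosing a Model by Explained Variation

The $W_j$ behave like responses in an ordinary regression with mean function $\beta_1$. For a candidate effect $g$, put
$$R^2(g)=1-\frac{\sum_j\{W_j-g(t_j)\}^2}{\sum_jW_j^2},\qquad d_n^2(g)=\frac1n\sum_j\{g(t_j)-\beta_1(t_j)\}^2.$$

**Theorem 2.** *Assume C, and let $\hat g$ maximize $R^2$ over a deterministic finite family $\mathcal A_n$. With probability tending to one, uniformly over $\mathcal M$,*
$$d_n^2(\hat g)\le\{1+o(1)\}\min_{g\in\mathcal A_n}d_n^2(g)+n^{-1+o(1)}\log(2\#\mathcal A_n).$$

The family need not contain the true effect. The remainder tends to zero even for $\exp(n^{1-\eta})$ candidates, with any fixed $\eta>0$.

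### 3.2 The Efficiency Bound at Each Level of Regularity

We measure regularity by the $q$-variation
$$\|f\|_{(q)}=\sup_{s_0<s_1<\cdots}\Big(\sum_i|f(s_i)-f(s_{i-1})|^q\Big)^{1/q},$$
which is also invariant under increasing transformations of time. Monotone effects and changepoint effects have finite $1$-variation. A Hölder function of exponent $s\le1$ has finite $1/s$-variation. For $q=\infty$ the expression is the oscillation, and it imposes no smoothness.

Fix $1<q\le\infty$ and a central model $(\beta^\circ,\Lambda^\circ)$ satisfying the inequalities of B strictly. If $q<\infty$, suppose that $\|\beta^\circ\|_{(q')}<\infty$ for some $1\le q'<q$. Quantities computed in the central model carry a circle. For small $\rho>0$, let $\mathcal N(q,\rho)$ consist of the models
$$\beta=\beta^\circ+\theta,\qquad d\Lambda_0=e^{\gamma}d\Lambda^\circ,\qquad \sup|\theta|+\sup|\gamma|+\|\theta\|_{(q)}\le\rho.$$
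The minimax risk over all estimators $\check B$ is
$$\mathcal R_n(q,\rho)=\inf_{\check B}\sup_{\mathcal N(q,\rho)}E\{\check B-B(\tau)\}^2.$$

Set $k(q)=1$ for $q\le4$, $k(q)=k$ for $2k<q\le2k+2$, and $k(\infty)=\infty$. The following condition on the support decides whether root-$n$ estimation is possible for finite $q$.

**(S$_k$)** If $a\in\Pi_k$ vanishes on $\mathcal S$, then $\partial a$ vanishes on $\mathcal S$.

Assumption A implies (S$_1$). Assumption C implies every (S$_k$), by Lemma 2 below.

**Theorem 3.** *Assume (S$_{k(q)}$) if $q<\infty$, and assume C if $q=\infty$. Then*
$$\lim_{\rho\to0}\liminf_n n\mathcal R_n(q,\rho)=\lim_{\rho\to0}\limsup_n n\mathcal R_n(q,\rho)=\int_0^\tau I_{k(q)}(P_t^\circ)\,dF^\circ(t).$$
*For $q<\infty$ this value is finite. If instead $q<\infty$ and (S$_{k(q)}$) fails, then $n\mathcal R_n(q,\rho)\to\infty$ for every $\rho$.*

Since $I_1(P)=[\operatorname{Cov}_P(Z)^{-1}]_{11}$, the value for $q\le4$ is the classical efficiency bound. For $q=\infty$, a finite bound is attained by $\hat B$. Under C, every $\Sigma_k^\circ(\tau)$ is finite and strictly smaller than $\Sigma^\circ_\infty(\tau)$, by Lemma 3. The optimal variance therefore has infinitely many jumps as a function of $q$.

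For finite $q$, the bound is attained by recentring the residual of order $k$ near the true coefficient. Let $b_H(y)$ solve $H^b[z]=y$, and put
$$\Psi(z,y;H)=b_1+w_k(z;H^b),\qquad b=b_H(y).$$
Choose integers $M\ge\max(4,k,q)$ and $r$ with $M\le r\le r_0=\lceil n^{1/4}\rceil$. For $j>r+r_0$, let $y_j$ be the mean of $\xi_{j-r-r_0},\dots,\xi_{j-r-1}$.

For a multi-index $\alpha$, write $y^\alpha=y_{(1)}\cdots y_{(s)}$ as a product of $s=|\alpha|$ coordinates, with repetitions. Let $U_{j,\alpha}(y)$ be the average of $\prod_{u=1}^s(\xi_{i_u}-y)_{(u)}$ over all distinct $i_1,\dots,i_s$ in $\{j-r,\dots,j-1\}$, with $U_{j,0}=1$. Define
$$\tilde W_j=\sum_{|\alpha|\le M}\frac{\nabla_y^\alpha\Psi(\xi_j,y_j;\hat H_{t_j})}{\alpha!}\,U_{j,\alpha}(y_j),\qquad \tilde B(t)=\frac1n\sum_{t_j\le t}\tilde W_j. \tag{3}$$
We set $\tilde W_j=0$ if the expression is undefined, exceeds $n$ in modulus, or involves $|b|>K+1$. Write $\operatorname{osc}_j(f)=\max_{j-r\le i\le j}|f(t_i)-f(t_j)|$ for $j>r$.

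**Proposition 2.** *Assume (S$_k$) and $q<\infty$. Uniformly in $r$ and over models of $\mathcal M$ with a common bound on $\|\beta\|_{(q)}$,*
$$\sqrt n\,\|\tilde B(\tau)-B(\tau)\|_2\le\Sigma_k(\tau)^{1/2}+O\Big(r^{-1/2}+n^{-1/2}\Big\|\sum_j\operatorname{osc}_j(\beta)^{k+1}\Big\|_2\Big)+o(1).$$
*If $q<2k+2$ and $r=\lceil\log n\rceil$, then in each such model $\sqrt n(\tilde B-B)$ converges in law to $\mathbb W\circ\Sigma_k$.*

### 3.3 When the Root-$n$ Rate Is Lost

**Theorem 4.** *Fix a small $\rho>0$.*

*(a) Under C, for every $0<\eta<1/2$,*
$$\{1-o(1)\}\,\Sigma^\circ_{\lfloor(1/2-\eta)\ell_n\rfloor}(\tau)\ \le\ n\mathcal R_n(\infty,\rho)\ \lesssim\ \Sigma^\circ_{\lceil(1/2+\eta)\ell_n\rceil}(\tau).$$
*The upper bound is achieved by $\hat B$ with $1/2<\omega<1/2+\eta$.*

*(b) Suppose that the first covariate takes exactly $d\ge2$ values and that (S$_{d-1}$) holds. Then $\mathcal R_n(q,\rho)$ is of order $n^{-1}$ for $q\le2d$. It equals $n^{-2d/q+o(1)}$ for $2d<q<\infty$, and it is bounded away from zero for $q=\infty$.*

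Condition (S$_{d-1}$) is automatic if $p=1$, if $d=2$, or if $\mathcal S$ is the product of the $d$ levels with a set of values of the other covariates. In particular, the cumulative effect of a binary treatment is uniformly root-$n$ estimable if and only if $q\le4$.

## 4. SOME WORKED EXAMPLES

### 4.1 Distortion of the drift

Let $H$ be uniform on $[-1,1]$. Then $w_k$ is the sum, over odd $s\le k$, of $2s+1$ times the Legendre polynomial of degree $s$. The scaled Schoenfeld residual has mean $3(\coth b-1/b)$ under $H^b$. At $b=2$ this is $1.61$, whereas the residuals of orders 3 and 5 have means $1.98$ and $1.999$.

### 4.2 The price of irregular effects

Take $p=1$, $\beta^\circ=0$ and censoring independent of $Z$, so that $P_t^\circ=Q$. Table 1 follows from Theorem 3 by orthogonalizing the monomials.

| Law of $Z$ | $q\le4$ | $4<q\le6$ | $6<q\le10$ | $q=\infty$ |
|---|---|---|---|---|
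| Uniform on $\{-1,1\}$ | $1$ | $\infty$ | $\infty$ | $\infty$ |
| Uniform on $\{-1,0,1\}$ | $3/2$ | $3/2$ | $\infty$ | $\infty$ |
| Uniform on $[-1,1]$ | $3$ | $3$ | $10$ | $\infty$ |
| Density $\frac{15}{16}(1-z^2)^2$ | $7$ | $7$ | $60/7$ | $10$ |

*Table 1. Local limit of $n\mathcal R_n/F^\circ(\tau)$.*

In the last row, abandoning all smoothness raises the standard error by about 20%. In the third row, $I_k=(k+1)(k+2)/2$ for odd $k$, so Theorem 4(a) gives the exact rate $\ell_n/\sqrt n$.

Symmetry hides the jump at $q=4$ in the last three rows. A law with variance $\sigma^2$, standardized moments $\mu_3,\mu_4$ and more than two support points has
$$I_2=\frac1{\sigma^2}\Big(1+\frac{\mu_3^2}{\mu_4-\mu_3^2-1}\Big).$$
Any skewness therefore makes the classical bound unattainable for $q>4$.

## 5. DISCUSSION

For a continuous covariate, the cumulative effect can be displayed without fitting or smoothing, provided that residuals of higher order are used. The resulting process is efficient for unrestricted effects whenever the information is finite. For a discrete covariate, some restriction on the effect is unavoidable, and Theorem 4 quantifies it.

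Our asymptotic results concern bounded covariates that are fixed in time, although Proposition 1 applies to any bounded risk set. The estimator (3) uses $K$ and $q$, and we have not addressed adaptation to an unknown $q$. Theorem 4(b) leaves a factor $n^{o(1)}$ undetermined. We have not studied finite-sample performance, which will depend on the dimension of $\Pi_k$ relative to the size of the risk sets.

## APPENDIX A. Preliminary Results

By A and B, the densities $dH_t/dQ$, $dP_t/dQ$ and $dF/d\Lambda_0$ are bounded above and away from zero, uniformly over $t\le\tau$ and $\mathcal M$. On $\mathcal N(q,\rho)$, both $dP_t/dP_t^\circ$ and $dF/dF^\circ$ are $1+O(\rho)$.

From now on, $\mathbf v$ is a vector of polynomials forming an orthonormal basis of the image of $\Pi_k$ in $L^2(Q)$. Under (S$_k$), formula (2) holds with this basis for every law $H$ on $\mathcal S$ whose Gram matrix is invertible.

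**Proof of Proposition 1.** Let $g(z)=\sum_{s>k}(b^Tz)^s/s!$. Applying (1) to $e^{b^Tz}-g$ gives
$$H[(w-b_1)e^{b^Tz}]=H[wg-\partial g].$$
Both $|g|$ and $|\partial g|$ are at most $e^{|b|}|b|^{k+1}/k!$. Also $H[|w|]\le I_k(H)^{1/2}$ and $H[e^{b^Tz}]\ge e^{-|b|}$. ∎

**Lemma 1.** *For each $s<\infty$, uniformly over $g$ with $|g|\le1$ on $\mathcal S$,*
$$\Big\|\sup_{t\le\tau,\,|b|\le K+1}\big|\hat H_t^b[g]-H_t^b[g]\big|\Big\|_s\lesssim n^{-1/2}.$$

*Proof.* Symmetrize and order the subjects by $X_i$. The inequalities of Doob and Khintchine then bound the $L^s$ norm of $\sup_t|n^{-1}\sum_iY_i(t)g(Z_i)-EY(t)g(Z)|$ by a multiple of $n^{-1/2}$. Apply this to each $g(z)z^\alpha$ and sum the power series of $e^{b^Tz}$. This controls the numerator and denominator of $\hat H_t^b[g]$. The population denominator is bounded below and the empirical ratio is bounded by one, so the result follows. ∎

**Lemma 2.** *Under C there is an integer $A$ with the following property. Each $a\in\Pi_k$, $k\ge1$, agrees on $\mathcal S$, together with its derivative $\partial a$, with a polynomial of degree at most $k+A$ whose coefficients have absolute sum at most $A^kQ[a^2]^{1/2}$.*

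*Proof.* The inequality of Brudnyi and Ganzburg (1973) states that
$$\sup_V|a|\le\{4p'\operatorname{vol}(V)/\operatorname{vol}(E)\}^k\sup_E|a|$$
for a convex body $V\subset\mathbb R^{p'}$, a measurable set $E\subset V$ of positive volume, and a polynomial of degree at most $k$.

Fix a value $z''$ of $Z''$. The conditional density of $Z'$ is bounded below on some set of positive volume. By Chebyshev's inequality, $|a(\cdot,z'')|\lesssim Q[a^2]^{1/2}$ on half of that set. Hence $|a(\cdot,z'')|\le e^{O(k)}Q[a^2]^{1/2}$ on the cube $[-1,1]^{p'}$. Expansion in products of Chebyshev polynomials gives the same form of bound for the coefficients. Finally, multiply each $a(\cdot,z'')$ by a fixed polynomial that is the indicator of $z''$ on the values of $Z''$, and sum. ∎

**Lemma 3.** *If $I_\infty(P)<\infty$, there is $\psi\in L^2(P)$ with $P[\psi a]=P[\partial a]$ for all $C^1$ functions $a$. Its projection on $\Pi_k$ is $w_k(\cdot\,;P)$, and $I_k(P)<P[\psi^2]=I_\infty(P)$. If $dH=e^f dP$ with $f\in C^1$, the corresponding function for $H$ is $\psi-\partial f$.*

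*Proof.* Polynomials are dense in $L^2(P)$ and in $C^1$ of the ball. The Riesz theorem therefore gives $\psi$, its projections and its norm. Applying the identity to $ae^f$ gives the last assertion.

If $I_k(P)=I_\infty(P)$, then $\psi$ equals a polynomial $w$ almost surely. The function $a=z_1\exp\{\int_0^{z_1}w(u,z_2,\dots,z_p)\,du\}$ satisfies $\partial a-wa>0$ everywhere, which contradicts the identity. ∎

We use the martingale central limit theorem in the following form (Jacod and Shiryaev, 2003, Theorem VIII.3.33). Suppose that martingale differences are bounded by constants tending to zero. Suppose that their conditional variances, summed up to an increasing family of stopping times, converge pointwise in probability to a continuous deterministic function $\Sigma$. Then the stopped sums converge in law to $\mathbb W\circ\Sigma$.

## APPENDIX B. Proofs of Theorem 1, Corollary 1 and Theorem 2

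**Theorem 1.** Take $k=k_n$. Stirling's formula gives $k!=n^{\omega+o(1)}$, whereas $e^{O(k)}=n^{o(1)}$. The vector $\mathbf v$ has at most $(k+1)^p$ entries. By Lemma 2, $|\mathbf v|+|\partial\mathbf v|\le n^{o(1)}$ on $\mathcal S$.

Call failure $j$ *good* if, for all $|b|\le K$, the entries of $\hat H^b_{t_j}[\mathbf v]$, $\hat H^b_{t_j}[\mathbf v\mathbf v^T]$ and $\hat H^b_{t_j}[\partial\mathbf v]$ are within $n^{-1/3}$ of their population values. This event belongs to $\mathcal G_j$. By Lemma 1, all failures are good except with probability $O(n^{-s})$, for every $s$. Since $|W_j|\le n$, the exceptional event is negligible even in mean square.

The eigenvalues of $H_t[\mathbf v\mathbf v^T]$ are bounded below. For good $j$, formula (2) therefore gives
$$\sup_{\mathcal S}|w_k(\cdot\,;H_{t_j})|\le n^{o(1)},\qquad \sup_{\mathcal S}|w_k(\cdot\,;\hat H_{t_j})-w_k(\cdot\,;H_{t_j})|\le n^{-1/3+o(1)}.$$
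Put $e_j=W_j-E(W_j\mid\mathcal G_j)$ for good $j$, and $e_j=0$ for all other $j\le n$. These are martingale differences, bounded by a constant $A_n=n^{o(1)}$. By (F1) and Proposition 1, for good $j$,
$$W_j=\beta_1(t_j)+e_j+D_j,\qquad |D_j|\le n^{-\omega+o(1)}=o(n^{-1/2}). \tag{4}$$

Let $V_j=E(e_j^2\mid\mathcal G_j)$ and $g_n(t)=\operatorname{Var}_{P_t}w_k(\cdot\,;H_t)$. For good $j$, we have $V_j=g_n(t_j)+O(n^{-1/4})$. Also
$$e^{-2K}I_k(H_t)\le g_n(t)\le e^{2K}I_k(H_t)\le n^{o(1)}. \tag{5}$$
The quantity $n^{-1}\sum_{t_j\le t}g_n(t_j)$ is an average over independent subjects of terms bounded by $n^{o(1)}$. Consequently
$$\frac1n\sum_{t_j\le t}V_j-\int_0^tg_n\,dF\longrightarrow0\quad\text{in }L^1, \tag{6}$$
uniformly over $\mathcal M$. Relations (4)–(6) prove (i).

For (ii), take any sequence of models. For $0\le u\le2$, sum $e_j/(\sqrt n s_n)$ up to the last index $J\le n$ with $\sum_{j\le J}V_j\le uns_n^2$. This is a stopping time because $V_j$ is predictable. The summed conditional variances tend to $\min(u,1)$, and at $u=2$ all terms are included with probability tending to one. The martingale central limit theorem gives (ii).

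For (iii), let $\psi_t$ be the function of Lemma 3 for $P_t$, which exists for $F$-almost every $t$. The function for $H_t$ is $\psi_t+\beta_1(t)$, and its projections converge to it in $L^2$. Hence $g_n(t)\to I_\infty(P_t)$ and $g_n(t)\lesssim1+I_\infty(P_t)$. Dominated convergence, (6) and the martingale central limit theorem at the stopping times $\bar N(t)$ complete the proof. ∎

**Corollary 1.** The sums $n^{-1}\sum e_j$, $n^{-1}\sum e_j\beta_1(t_j)$ and $n^{-1}\sum(e_j^2-V_j)$ have mean zero and variance at most $n^{-1+o(1)}$. With probability tending to one, $\bar N(\tau)/n$ is bounded below. Let $\bar\beta$ be the mean of the $\beta_1(t_j)$. Then (4) and (6) give
$$\hat s^2=s_n^2+\frac1n\sum_j\{\beta_1(t_j)-\bar\beta\}^2+o_P(1).$$
Both assertions follow from Theorem 1(ii). ∎

**Theorem 2.** Put $f_j=g(t_j)-\beta_1(t_j)$, which is $\mathcal G_j$-measurable. By Hoeffding's lemma, $\exp(\lambda\sum f_je_j-\lambda^2A_n^2\sum f_j^2/2)$ has expectation at most one. Take $\lambda=\pm(A_n^2\log n)^{-1}$ and use a union bound. With probability at least $1-1/n$, for all $g\in\mathcal A_n$,
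$$\Big|\sum f_je_j\Big|\le\frac{\sum f_j^2}{2\log n}+A_n^2\log n\,\log(2n\#\mathcal A_n).$$
By (4), $|\sum f_jD_j|\le\sum f_j^2/(2\log n)+o(1)$. Maximizing $R^2$ is the same as minimizing $\sum f_j^2-2\sum f_j(e_j+D_j)$. Comparing $\hat g$ with a minimizer of $d_n$ gives the result. ∎

## APPENDIX C. Proof of Proposition 2

Here $k$ and $M$ are fixed, and no constant depends on $r$. The first $r+r_0$ failures contribute $O(n^{-3/4})$ and are omitted.

**Step 1: two facts about the $U$-statistics.** Let $\bar\xi_j$ be the mean of $\xi_{j-r},\dots,\xi_{j-1}$. For $|y|\le1$,
$$|U_{j,\alpha}(y)|\lesssim(|\bar\xi_j-y|+r^{-1/2})^{|\alpha|}. \tag{7}$$
To see this, use inclusion–exclusion to write the sum over distinct indices as a combination of unrestricted sums, indexed by partitions of the factors. After normalization, a singleton contributes at most $|\bar\xi_j-y|$. A block of size $s\ge2$ contributes $O(r^{1-s})=O(r^{-s/2})$.

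Next, for a polynomial $a$ of degree at most $M$,
$$\sum_{|\alpha|\le M}\nabla^\alpha a(y)\,U_{j,\alpha}(y)/\alpha!\quad\text{does not depend on }y. \tag{8}$$
Indeed, the derivative of $U_{j,\alpha}$ in $y_l$ is $-\alpha_lU_{j,\alpha'}$, where $\alpha'$ is $\alpha$ with its $l$th entry reduced by one. The derivative of the sum therefore telescopes to zero.

**Step 2: oscillations.** Within one residue class of $j$ modulo $r$, the windows overlap only at their endpoints. Thus $\sum_j\operatorname{osc}_j(f)^q\le r\|f\|_{(q)}^q$. Using Jensen's inequality for $s\le q$ and $\operatorname{osc}_j(f)\le\|f\|_{(q)}$ for $s>q$, we obtain
$$\frac1n\sum_j\operatorname{osc}_j(f)^s\le(r/n)^{\min(1,s/q)}\|f\|_{(q)}^s. \tag{9}$$
The function $x(t)=P_t[z]$ satisfies
$$|x(t)-x(s)|\lesssim|\beta(t)-\beta(s)|+|\Pr(X\ge t)-\Pr(X\ge s)|, \tag{10}$$
so its $q$-variation is bounded.

Put $x_j=x(t_j)$ and $o_j=\operatorname{osc}_j(x)$. Let $o_j'$ be the same oscillation over $r+r_0$ failures, and set
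$$\eta_j=|\bar\xi_j-x_j|+r^{-1/2},\qquad\eta_j'=|y_j-x_j|.$$
By (F2), for each fixed $s\ge1$,
$$E(\eta_j^s\mid\mathcal T)\lesssim o_j^s+r^{-s/2},\qquad E\{(\eta_j')^s\mid\mathcal T\}\lesssim(o_j')^s+r_0^{-s/2}.$$
Minkowski's inequality, (9) and $M\ge\max(4,q)$ now give
$$\Big\|\frac1n\sum_j(\eta_j+\eta_j')\Big\|_4\lesssim r^{-1/2}+o(1),\qquad\Big\|\frac1n\sum_j(\eta_j')^{M+1}\Big\|_2\lesssim n^{-5/8}. \tag{11}$$

**Step 3: regularity of $\Psi$.** Consider laws $H$ on $\mathcal S$ for which the eigenvalues of $H[\mathbf v\mathbf v^T]$ are at least $c$, where $2c$ is a uniform lower bound for the laws $H_t$. Call $j$ good if $\hat H_{t_j}$ is such a law. By Lemma 1, we may set $\tilde W_j=0$ for all other $j$, at negligible cost in mean square.

For these laws, $\operatorname{Cov}_{H^b}(Z)$ is bounded below on $|b|\le K+1$. The function $b\mapsto\log H[e^{b^Tz}]$ is therefore uniformly strongly convex there. Hence there is $c_1>0$ such that, whenever $|b'|\le K$, the inverse $b_H$ exists on the ball of radius $2c_1$ about $H^{b'}[z]$. On that ball it is uniformly Lipschitz and has norm less than $K+1$.

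Apart from the term $b_1$ in $\Psi$ itself, the coefficients of $\nabla_y^\alpha\Psi$ in the basis $\mathbf v$ are fixed rational functions of finitely many moments of $H^{b_H(y)}$. Their denominators are products of powers of the Gram and covariance determinants. For $|\alpha|\le M+1$ they are thus bounded and Lipschitz in these moments. In particular, $\tilde W_j$ is bounded.

Let $\Delta$ be the largest difference between these moments under $\hat H_t^b$ and $H_t^b$, over $t\le\tau$ and $|b|\le K+1$. Lemma 1 gives $\|\Delta\|_s\lesssim n^{-1/2}$. If $\Delta$ is below a small constant $c_2$ and $|y-x_j|\le c_1$, strong convexity gives $|b_{\hat H_{t_j}}(y)-b_{H_{t_j}}(y)|\lesssim\Delta$. The corresponding derivatives of $\Psi$ then differ by $O(\Delta)$.

**Step 4: the martingale part.** Put $e_j=\tilde W_j-E(\tilde W_j\mid\mathcal G_j)$. By Step 3 and (7), the polynomial evaluated at $\xi_j$ in (3) equals
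$$\beta_1(t_j)+w_k(\cdot\,;P_{t_j})+O(\eta_j+\eta_j'+\Delta)$$
on $\mathcal S$. This is trivially true, by boundedness, when $\eta'_j>c_1$ or $\Delta>c_2$. By (F1), (11) and the law of large numbers,
$$\Big\|\frac1n\sum_{t_j\le t}E(e_j^2\mid\mathcal G_j)-\Sigma_k(t)\Big\|_1\lesssim r^{-1/2}+o(1). \tag{12}$$

**Step 5: removing the empirical risk set from the drift.** Let $D_j=E(\tilde W_j\mid\mathcal G_j)-\beta_1(t_j)$. Define
$$\phi_j(y)=P_{t_j}[\Psi(\cdot,y;H_{t_j})]-\beta_1(t_j),$$
and define $\hat\phi_j$ in the same way from $\hat P_{t_j}$ and $\hat H_{t_j}$. Apply Proposition 1 to the law $H^b$ and the tilt $\beta(t_j)-b$. It gives
$$|\phi_j(y)|\lesssim|y-x_j|^{k+1},\qquad|\hat\phi_j(y)|\lesssim|y-\hat P_{t_j}[z]|^{k+1}. \tag{13}$$
Put
$$D_j^*=1\{\eta_j'\le c_1\}\sum_{|\alpha|\le M}\nabla^\alpha\phi_j(y_j)\,U_{j,\alpha}(y_j)/\alpha!.$$

When $\eta_j'\le c_1$ and $\Delta\le c_2$, the variable $D_j$ is the same sum with $\hat\phi_j$ in place of $\phi_j$. By (7), the terms with $|\alpha|\ge1$ differ by $O\{\Delta(\eta_j+\eta_j')\}$. For $\alpha=0$, the function $\hat\phi_j-\phi_j$ is $O(\Delta^2)$ at $x_j$ by (13), and its gradient is $O(\Delta)$. Outside this event, $D_j$ and $D_j^*$ are bounded. In all cases,
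$$|D_j-D_j^*|\lesssim\Delta(\Delta+\eta_j+\eta_j')+(\eta_j')^{M+1}. \tag{14}$$

**Step 6: the remaining drift.** Let $a_j$ be the Taylor polynomial of $\phi_j$ at $y_j$, of degree $M$. By (8),
$$D_j^*=1\{\eta_j'\le c_1\}\sum_{|\alpha|\le M}\nabla^\alpha a_j(x_j)\,U_{j,\alpha}(x_j)/\alpha!.$$
All the coefficients are bounded. For $|\alpha|\le k$, Taylor's theorem and (13) give $|\nabla^\alpha a_j(x_j)|\lesssim(\eta_j')^{M+1-|\alpha|}$.

Let $\mathcal H_j=\mathcal T\vee\sigma(\xi_i:i<j-r)$. The coefficients are $\mathcal H_j$-measurable. By (F2) and the distinctness of the indices, $|E\{U_{j,\alpha}(x_j)\mid\mathcal H_j\}|\le o_j^{|\alpha|}$. Therefore
$$|E(D_j^*\mid\mathcal H_j)|\lesssim o_j^{k+1}+(\eta_j')^{M+1}. \tag{15}$$

Changing one $\xi_i$ changes $U_{j,\alpha}(x_j)$ by $O(1/r)$ if $|\alpha|=1$. If $|\alpha|\ge2$, the change is $O(\eta_j/r)$, by (7) applied to the other $r-1$ points. The Efron–Stein inequality gives
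$$\operatorname{Var}(D_j^*\mid\mathcal H_j)\lesssim r^{-1}\{(\eta_j')^2+o_j^2+r^{-1}\}.$$
Within each residue class modulo $r$, the variables $D_j^*-E(D_j^*\mid\mathcal H_j)$ are martingale differences. Apply Doob's inequality within classes and Cauchy–Schwarz across classes to obtain
$$E\max_J\Big|\sum_{j\le J}\{D_j^*-E(D_j^*\mid\mathcal H_j)\}\Big|^2\le4r\,E\sum_j\operatorname{Var}(D_j^*\mid\mathcal H_j)\lesssim n\{r^{-1}+o(1)\}.$$

Combining this with (10), (11), (14) and (15) yields
$$n^{-1/2}\Big\|\max_J\Big|\sum_{j\le J}D_j\Big|\Big\|_2\lesssim r^{-1/2}+n^{-1/2}\Big\|\sum_j\operatorname{osc}_j(\beta)^{k+1}\Big\|_2+o(1).$$
Together with (12), this proves the risk bound. If $q<2k+2$ and $r=\lceil\log n\rceil$, the right side tends to zero by (9). The martingale central limit theorem then gives the weak convergence. ∎

## APPENDIX D. Upper Bounds in Theorems 3 and 4

**Theorem 3, finite $q$.** Use Proposition 2 with $k=k(q)$ and $r$ fixed. Since $q'<q\le2k+2$, applying (9) separately to $\beta^\circ$ and $\theta$ gives
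$$n^{-1/2}\sum_j\operatorname{osc}_j(\beta)^{k+1}\lesssim r^{1/2}\rho^{k+1}+o(1).$$
By (2), $\Sigma_k(\tau)=\Sigma_k^\circ(\tau)+O(\rho)$ on the neighbourhood, and $\Sigma_k^\circ(\tau)$ is finite. Let $n\to\infty$, then $\rho\to0$, then $r\to\infty$.

**Theorem 3, $q=\infty$.** We may suppose that $\Sigma_\infty^\circ(\tau)<\infty$. Up to a factor depending only on $t$,
$$\frac{dH_t}{dP_t^\circ}(z)=\exp\{-\beta^\circ(t)^Tz+\Lambda^\circ(t\mid z)-\Lambda(t\mid z)\}. \tag{16}$$
The function of Lemma 3 for $H_t$ is therefore $\psi_t^\circ+\beta_1^\circ(t)+O(\rho)$. In $L^2(Q)$, its projection $w_k(\cdot\,;H_t)$ lies within $O\{\rho+\operatorname{dist}(\psi_t^\circ,\Pi_k)\}$ of $\psi_t^\circ+\beta_1^\circ(t)$. Dominated convergence gives
$$\lim_{\rho\to0}\limsup_n\sup_{\mathcal N(\infty,\rho)}s_n^2\le\Sigma_\infty^\circ(\tau).$$
Now apply Theorem 1(i).

**Theorem 4(a).** Put $k'=\lceil(1/2+\eta)\ell_n\rceil$. By Theorem 1(i) and (5), it suffices to prove that $I_{k_n}(H_t)\lesssim I_{k'}(P_t^\circ)$.

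The density (16) is entire and is uniformly bounded on each complex polydisc. Let $f$ be its Taylor polynomial of degree $k'-k_n$, a degree proportional to $k_n$. By Cauchy's estimates, the approximation error in $C^1$ of the ball is $O(e^{-sk_n})$ for every $s$. If $a\in\Pi_{k_n}$ and $H_t[a^2]\le1$, Lemma 2 then gives
$$|H_t[\partial a]|=\big|P_t^\circ[\partial(fa)]-P_t^\circ[a\,\partial f]\big|+o(1)\lesssim I_{k'}(P_t^\circ)^{1/2}+1.$$
This suffices, because $I_{k'}\ge1$.

**Theorem 4(b).** Proposition 2 with $k=d-1$ and $r=M$, together with (9), gives $\mathcal R_n\lesssim n^{-1}+n^{-2d/q}$. ∎

## APPENDIX E. Lower Bounds in Theorems 3 and 4

### E.1 Priors on short intervals

We reveal all the pairs $(Z_i,C_i)$ at time zero, which can only lower the minimax risk. Write $\tilde z=(1,z)$ and $\vartheta=(\gamma,\theta)$. For a signed measure $\nu$, put $\mathcal L\nu(z)=\int e^{\vartheta^T\tilde z}d\nu(\vartheta)$.

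Cut $(0,\tau]$ into $m\ge n$ bins $J_l=(\tau_{l-1},\tau_l]$ of equal $\Lambda^\circ$-mass, and put $\mu=n/m$. On $J_l$, multiply the central hazard by $e^{\vartheta_l^T\tilde z}$. The $\vartheta_l$ are independent with laws $p^0+\nu_l$, where $\nu_l$ has total mass zero. These laws are supported on a finite grid on which $|\gamma|\le1$ and $|\theta|\lesssim\varepsilon\le1$. The perturbation of $\beta$ has $q$-variation $O(\varepsilon m^{1/q})$.

Let $N_l$ be the number of failures in $J_l$, and let $\Xi_l$ be the sum of their vectors $\tilde z$. Put
$$\Gamma_l(\vartheta)=\sum_i\int_{J_l}Y_i(t)\,e^{\vartheta^T\tilde Z_i+\beta^\circ(t)^TZ_i}\,d\Lambda^\circ(t),\qquad L_l(\vartheta)=\exp\{\vartheta^T\Xi_l-\Gamma_l(\vartheta)+\Gamma_l(0)\}.$$
The likelihood ratio with respect to the central model is $\prod_lL_l(\vartheta_l)$. The mixture likelihood ratio is therefore
$$\prod_lf_l,\qquad f_l=\int L_l\,d(p^0+\nu_l).$$

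Under the central model, each $L_l(\vartheta)$ has conditional mean one given the history at $\tau_{l-1}$. The function $\Gamma_l$ and its derivatives of any fixed order are $O(\mu)$. In all the models considered, conditionally on that history,
$$\Pr(N_l\ge s)\le\{O(\mu)\}^s/s!. \tag{17}$$

**Lemma 4.** *Suppose that $|\mathcal L(p^0+\nu_l)-1|\le u$ and $|\partial\mathcal L\nu_l|\le G$ on $\mathcal S$, for all $l$. There is a statistic $B_0$, not depending on the $\nu_l$, such that under the mixture*
$$\Big\|B(\tau)-B_0-\sum_l\int_{J_l}P_t^\circ[\partial\mathcal L\nu_l]\,dF^\circ\Big\|_2\lesssim\varepsilon n^{-1/2}+G(u+n^{-1/2}).$$

*Proof.* We have $B(\tau)=n^{-1}\sum_j\beta_1^\circ(t_j)+n^{-1}\sum_l\theta_{l,1}N_l$, and the first term is a statistic. We make three replacements in the second.

First, replace $N_l$ by its compensator $\Gamma_l(\vartheta_l)$. The martingale error is $O(\varepsilon n^{-1/2})$ in $L^2$.

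Next, replace $Y_i(t)$ by $1\{X_i>\tau_{l-1}\}$ in $\Gamma_l$. Each subject leaves the risk set once, so the error is $O(\varepsilon/m)$.

Finally, replace each summand by its conditional mean given the earlier history and the earlier $\vartheta$'s, of which $\vartheta_l$ is independent. The summands are $O(\varepsilon\mu)$, so this martingale error is $O(\varepsilon m^{-1/2})$.

The part of the conditional means due to $p^0$ is a statistic, which we include in $B_0$. The remaining part is
$$\frac1n\sum_i\sum_l1\{X_i>\tau_{l-1}\}\,\partial\mathcal L\nu_l(Z_i)\int_{J_l}e^{\beta^\circ(t)^TZ_i}d\Lambda^\circ(t).$$
Given all the $\vartheta_l$, this is an average of $n$ independent terms of size $O(G)$. Its conditional mean differs from the sum in the lemma by at most a multiple of
$$G\Big\{m^{-1}+\iint|\Lambda(t\mid z)-\Lambda^\circ(t\mid z)|\,d\Lambda^\circ(t)\,dQ(z)\Big\}.$$
The difference of cumulative hazards is a sum of at most $m$ independent terms of size $O(1/m)$, with total mean $O(u)$. Its $L^2$ norm is $O(u+m^{-1/2})$. ∎

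### E.2 An information bound for the mixtures

We use the van Trees inequality (Gill and Levit, 1995). Give a parameter $h\in[-h_0,h_0]$ the prior density $h_0^{-1}\cos^2\{\pi h/(2h_0)\}$. Suppose that the likelihood is positive and continuously differentiable, with centred score and Fisher information at most $\mathcal I$. Then every estimator of $h$ has Bayes squared error at least $1/(\mathcal I+\pi^2/h_0^2)$.

Take $\nu_l=hn^{-1/2}\chi_l$, and set
$$g_l=\mathcal L\chi_l,\qquad\kappa_n=\sum_l\int_{J_l}P_t^\circ[\partial g_l]\,dF^\circ,\qquad\sigma_n^2=\sum_l\int_{J_l}P_t^\circ[g_l^2]\,dF^\circ.$$

**Lemma 5.** *Suppose that $\kappa_n>0$ and that $|\vartheta|\lesssim\varepsilon\to0$ on the grid. For $|h|\le h_0$, suppose that $p^0+\nu_l$ has positive masses, that the models lie in $\mathcal N(q,\rho)$, and that the bound of Lemma 4 is uniformly $o(n^{-1/2})$. Suppose also that, for constants $E_n\ge1$ with $E_n^2\mu\to0$,*
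$$\int L_l\,d\chi_l=\begin{cases}O(E_n\mu),&N_l=0,\\ g_l(\xi)+O(E_n\mu),&N_l=1,\\ O(E_ne^{O(N_l)}),&N_l\ge2,\end{cases} \tag{18}$$
*where $\xi$ is the covariate of the single failure. Then*
$$\{n\mathcal R_n(q,\rho)\}^{1/2}+o(1)\ge\frac{\kappa_n}{[\{1+o(1)\}\sigma_n^2+\pi^2/h_0^2+o(1)]^{1/2}}.$$

*Proof.* The score for $h$ is $n^{-1/2}\sum_l\zeta_l$, where $\zeta_l=f_l^{-1}\int L_l\,d\chi_l$. Under the mixture, the conditional density of the data in bin $l$ is $f_l$, relative to the central model. The conditional mean of $\zeta_l$ is thus the total mass of $\chi_l$, which is zero. The information is therefore $n^{-1}\sum_lE\zeta_l^2$.

We have $f_l=\exp\{O(\varepsilon(N_l+\mu))\}$. By (17) and (18), bins with $N_l\ne1$ contribute $O(n^{-1}mE_n^2\mu^2)=o(1)$. In each model, the law of one subject has density $1+O(\varepsilon)$ with respect to the central law. Bins with $N_l=1$ thus contribute at most $\{1+o(1)\}\sigma_n^2+o(1)$.

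By Lemma 4, $\sqrt n\{B(\tau)-B_0\}=h\kappa_n+o(1)$ in $L^2$. Apply the van Trees inequality to $\sqrt n(\check B-B_0)/\kappa_n$, and bound the Bayes risk of $\check B$ by its maximum risk. ∎

### E.3 Proof of the lower bound in Theorem 3

Let $a(t,\cdot)\in\Pi_k$ have bounded measurable coefficients. Put
$$\kappa=\int P_t^\circ[\partial a(t,\cdot)]\,dF^\circ,\qquad\sigma^2=\int P_t^\circ[a(t,\cdot)^2]\,dF^\circ.$$
We claim that, if $2k<q<\infty$ and $\kappa>0$, then for every $\rho$,
$$\liminf_nn\mathcal R_n(q,\rho)\ge\kappa^2/\sigma^2, \tag{19}$$
where the right side is infinite if $\sigma=0$.

Take $m=\lceil n\log n\rceil$ and $\varepsilon=m^{-1/q}/\log n$. Let $p^0$ be uniform on $\{0,\varepsilon,\dots,k\varepsilon\}^{p+1}$. For large $n$, all the resulting models lie in $\mathcal N(q,\rho)$.

Let $a_l$ be the $\Lambda^\circ$-average of $a(t,\cdot)$ over $J_l$. As step functions of $t$, the averaged coefficients converge in $L^2(\Lambda^\circ)$ to those of $a$. Using the constant coordinate of $\tilde z$, write $a_l(z)=\sum_{|\alpha|=k}a_{l,\alpha}\tilde z^\alpha$. Define $\chi_l$ by
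$$\int f\,d\chi_l=\sum_{|\alpha|=k}a_{l,\alpha}\nabla_\varepsilon^\alpha f(0),$$
where $\nabla_\varepsilon^\alpha$ is the forward difference quotient with step $\varepsilon$.

This measure has total mass zero, and its masses are $O(\varepsilon^{-k})=o(\sqrt n)$ because $q>2k$. So $p^0+\nu_l$ is a positive probability law for large $n$. The function $g_l$ is obtained from $a_l$ by replacing each $\tilde z_i$ with $(e^{\varepsilon\tilde z_i}-1)/\varepsilon$. Hence $g_l-a_l$ and $\partial(g_l-a_l)$ are $O(\varepsilon)$, and $(\kappa_n,\sigma_n)\to(\kappa,\sigma)$. Lemma 4 applies with $u=O(\varepsilon)$ and $G=O(n^{-1/2})$.

Difference quotients are averages of derivatives, so $|\int f\,d\chi_l|$ is bounded by a multiple of the largest derivative of $f$ of order $k$ on the convex hull of the grid. For $N_l\le1$, these derivatives of $L_l-e^{\vartheta^T\Xi_l}$ are $O(\mu)$. For $N_l\ge2$, those of $L_l$ are at most $e^{O(N_l)}$. Thus (18) holds with $E_n=1$. Lemma 5, followed by $h_0\to\infty$, proves (19).

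For $k=1$, inequality (19) holds for every $q>1$. By $L^2$ approximation, it suffices to treat coefficients that are step functions. Multiply the central hazard by $\exp\{hn^{-1/2}a(t,z)\}$. The information for $h$ is $E\{\delta a(X,Z)^2\}\to\sigma^2$, and
$$\sqrt n\Big\{B(\tau)-\frac1n\sum_j\beta_1^\circ(t_j)\Big\}=\frac hn\sum_j\partial a(t_j,\cdot)\longrightarrow h\kappa$$
in $L^2$, uniformly for $|h|\le h_0$. The van Trees inequality applies directly.

Under (S$_k$), take $a(t,\cdot)=w_k(\cdot\,;P_t^\circ)$ as given by (2). Then $\kappa=\sigma^2=\Sigma_k^\circ(\tau)$, which gives the lower bound for finite $q$. The neighbourhoods increase with $q$, so monotone convergence gives the bound for $q=\infty$.

Suppose now that (S$_k$) fails, and let $a_0\in\Pi_k$ vanish on $\mathcal S$ while $\partial a_0$ does not. After an arbitrarily small move of the centre, we may assume that
$$\int|P_t^\circ[\partial a_0]|\,dF^\circ>0. \tag{20}$$
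Indeed, for each $t$ the analytic function $b\mapsto(P_t^\circ)^b[\partial a_0]$ is not identically zero, by uniqueness of Laplace transforms. By Fubini's theorem, there is an arbitrarily small $b$ for which its modulus exceeds some $c>0$ on a set of times of positive $\Lambda^\circ$-measure. Add $b$ to $\beta^\circ$ on an interval that meets this set in positive measure. The at-risk laws change by at most a multiple of the $\Lambda^\circ$-mass of the interval. If that mass is small enough, (20) holds at the new centre.

For small $b$, the $\rho/2$-neighbourhood of the new centre lies in $\mathcal N(q,\rho)$. Apply (19) there with $a(t,z)=\operatorname{sign}(P_t^\circ[\partial a_0])\,a_0(z)$. Then $\kappa>0$ and $\sigma=0$, so $n\mathcal R_n\to\infty$. ∎

### E.4 Proof of the lower bound in Theorem 4(a)

Let $k=\lfloor(1/2-\eta)\ell_n\rfloor$, so that $k!=n^{1/2-\eta+o(1)}$, and let $a(t,\cdot)=w_k(\cdot\,;P_t^\circ)$. Apply Lemma 2 to the entries of $\mathbf v$ in (2). We may then represent $a(t,\cdot)$ with degree at most $k+A$ and with measurable coefficients of absolute sum at most $n^{o(1)}$. Since $q=\infty$, the number of bins is unrestricted. Choose $m\ge n^3$ so large that the bin averages $a_l$ approximate these coefficients within $1/n$ in $L^2(\Lambda^\circ)$.

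Take $\varepsilon=1/\log\log n$ and the grid $\{i\varepsilon/(2k):0\le i\le2k\}^{p+1}$, which has $n^{o(1)}$ points. For a function $f$ on the grid, let $\mathcal Jf$ be its tensor Lagrange interpolant. Define
$$\int f\,d\chi_l=\Big(\frac{\partial}{\partial\gamma}\,a_l(\nabla_\theta)\,\mathcal Jf\Big)(0).$$
This measure has total mass zero. In the variable $\vartheta/\varepsilon$, each Lagrange basis polynomial has coefficients of absolute sum at most $(4e)^{2k(p+1)}=n^{o(1)}$. The total variation of $\chi_l$ is therefore at most
$$n^{o(1)}(k+A+1)!\,\varepsilon^{-k-A-1}=n^{1/2-\eta+o(1)}.$$

Interpolation is exact for the Taylor polynomial of degree $2k$ of $\vartheta\mapsto e^{\vartheta^T\tilde z}$, and $\chi_l$ integrates that polynomial to $a_l(z)$. On the grid, the Taylor remainder and its derivative in $z_1$ are $O(1/(2k)!)=n^{-1+2\eta+o(1)}$. Hence $g_l-a_l$ and $\partial(g_l-a_l)$ are at most $n^{-1/2+\eta+o(1)}$ in modulus. It follows that both $\kappa_n$ and $\sigma_n^2$ equal $\Sigma_k^\circ(\tau)+o(1)$.

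Let $p^0$ put mass $1-n^{-\eta/2}$ at zero and spread the rest uniformly over the grid. The masses of $\nu_l$ are at most $n^{-\eta+o(1)}$, so $p^0+\nu_l$ is positive for large $n$. Lemma 4 applies with $u=O(n^{-\eta/2})$ and $G=n^{-1/2+o(1)}$, and its bound is $o(n^{-1/2})$.

Since $L_l=e^{\vartheta^T\Xi_l}\{1+O(\mu)\}$, the total variation bound gives (18) with $E_n=\sqrt n$. Also $E_n^2\mu\le1/n$. Apply Lemma 5 and let $h_0\to\infty$, recalling that $\Sigma_k^\circ(\tau)$ is bounded away from zero. ∎

### E.5 Proof of the lower bound in Theorem 4(b)

The case $q\le2d$ follows from (19) with $k=1$. Let the levels be $u_1,\dots,u_d$, and put $a_0(z)=\prod_i(z_1-u_i)$. Move the centre as in E.3 so that (20) holds, and call that integral $\kappa$. Let $\varsigma_l\in[-1,1]$ be the $\Lambda^\circ$-average of $\operatorname{sign}P_t^\circ[\partial a_0]$ over $J_l$.

Fix a small $\eta>0$ and an integer $M>1/\eta$, and take $m=\lceil n^{1+\eta}\rceil$. For $2d<q<\infty$, put $\varepsilon=m^{-1/q}/\log n$, so that $\sqrt n\,\varepsilon^d\to\infty$ when $\eta$ is small. For $q=\infty$, let $\varepsilon$ be a small constant.

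Let $\lambda=e^\gamma$ range over $2M+1$ points placed symmetrically about one, all with $|\gamma|\le\rho/4$. By the Vandermonde determinant, these points carry a signed measure $\chi$ with
$$\int\lambda^s\,d\chi=1\{s=1\},\qquad0\le s\le M.$$
Let $\theta=(\theta_1,0,\dots,0)$ with $\theta_1\in\{0,\varepsilon,\dots,d\varepsilon\}$. These points carry a signed measure $\chi'$, with bounded masses, such that
$$\int e^{\theta_1z_1}d\chi'=\prod_{i=1}^d(e^{\varepsilon z_1}-e^{\varepsilon u_i}).$$
Let $p^0$ be uniform on the product grid. Consider the two priors given by $\nu_l^\pm=\pm c\,\varsigma_l\,\chi\otimes\chi'$. The constant $c>0$ is independent of $n$ and $\varepsilon$, and is small enough to keep all masses positive.

*The two mixtures cannot be distinguished.* Expand
$$L_l=e^{\Gamma_l(0)}\sum_{s\ge0}\frac{(-1)^s}{s!}\,\lambda^{N_l+s}\,\Gamma_l(0,\theta)^s\prod_{t_j\in J_l}e^{\theta^T\xi_j}.$$
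The measure $\chi$ annihilates every term with $N_l+s\le M$ and $N_l+s\ne1$. A term with $N_l+s=1$ is $\lambda$ times a linear combination of functions $e^{\theta^Tz}$ with $z\in\mathcal S$, so $\chi'$ annihilates it.

By (17), the conditional mean of $|f_l^+-f_l^-|$ under the central model is thus $O(\mu^{M+1})$. Telescope the difference $\prod_lf_l^+-\prod_lf_l^-$, and use the fact that each factor has conditional mean one. The total variation distance between the mixtures is $O(m\mu^{M+1})=O(n^{1-\eta M})\to0$.

*The two targets are separated.* On $\mathcal S$,
$$\mathcal L(p^0+\nu_l^\pm)=1+O(\varepsilon),\qquad\partial\mathcal L\nu_l^\pm=\pm c\,\varsigma_l\,\varepsilon^d\{\partial a_0+O(\varepsilon)\}.$$
Under the respective mixtures, Lemma 4 gives
$$\|B(\tau)-B_0\mp c\kappa\varepsilon^d\|_2\le\varepsilon^d\{O(\varepsilon)+o(1)\}\le c\kappa\varepsilon^d/10$$
for large $n$, provided that $\varepsilon$ is small enough when $q=\infty$.

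Suppose that an estimator $\check B$ had maximum root mean squared error at most $c\kappa\varepsilon^d/10$. By Chebyshev's inequality, the sign of $\check B-B_0$ would identify the mixture with both error probabilities at most $1/25$. This is impossible for large $n$, so $\mathcal R_n\gtrsim\varepsilon^{2d}$.

For $q=\infty$, this bound is a positive constant. For finite $q$, it is $n^{-2d(1+\eta)/q+o(1)}$, and $\eta$ is arbitrarily small. ∎

## REFERENCES

Aronow, P. M. and Lopatto, P. (2026). Nearly-minimax variance estimation under rough random design. arXiv:2607.13170.

Bhattacharyya, A. (1946). On some analogues of the amount of information and their use in statistical estimation. *Sankhyā* 8, 1–14.

Bickel, P. J. and Ritov, Y. (1988). Estimating integrated squared density derivatives: sharp best order of convergence estimates. *Sankhyā A* 50, 381–393.

Birgé, L. and Massart, P. (1995). Estimation of integral functionals of a density. *Annals of Statistics* 23, 11–29.

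Brudnyi, Yu. A. and Ganzburg, M. I. (1973). On an extremal problem for polynomials in $n$ variables. *Mathematics of the USSR-Izvestiya* 7, 345–356.

Chauvel, C. and O'Quigley, J. (2014). Survival model construction guided by fit and predictive strength. arXiv:1405.6900.

Cox, D. D. (1985). A penalty method for nonparametric estimation of the logarithmic derivative of a density function. *Annals of the Institute of Statistical Mathematics* 37, 271–288.

Cox, D. R. (1972). Regression models and life-tables. *Journal of the Royal Statistical Society B* 34, 187–220.

Gill, R. D. and Levit, B. Y. (1995). Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli* 1, 59–79.

Grambsch, P. M. and Therneau, T. M. (1994). Proportional hazards tests and diagnostics based on weighted residuals. *Biometrika* 81, 515–526.

Härdle, W. and Stoker, T. M. (1989). Investigating smooth multiple regression by the method of average derivatives. *Journal of the American Statistical Association* 84, 986–995.

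Hyvärinen, A. (2005). Estimation of non-normalized statistical models by score matching. *Journal of Machine Learning Research* 6, 695–709.

Jacod, J. and Shiryaev, A. N. (2003). *Limit Theorems for Stochastic Processes*, 2nd ed. Springer.

Jarrett, R. G. (1984). Bounds and expansions for Fisher information when the moments are known. *Biometrika* 71, 101–113.

Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. *Probability Theory and Related Fields* 113, 221–253.

Martinussen, T., Scheike, T. H. and Skovgaard, I. M. (2002). Efficient estimation of fixed and time-varying covariate effects in multiplicative intensity models. *Scandinavian Journal of Statistics* 29, 57–74.

Mies, F. (2023). Functional estimation and change detection for nonstationary time series. *Journal of the American Statistical Association* 118; arXiv:2212.00447.

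Murphy, S. A. and Sen, P. K. (1991). Time-dependent coefficients in a Cox-type regression model. *Stochastic Processes and their Applications* 39, 153–180.

Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* 2, 335–421.

Robins, J. M. and Ritov, Y. (1997). Toward a curse of dimensionality appropriate (CODA) asymptotic theory for semi-parametric models. *Statistics in Medicine* 16, 285–319.

Scheike, T. H. and Martinussen, T. (2004). On estimation and tests of time-varying effects in the proportional hazards model. *Scandinavian Journal of Statistics* 31, 51–62.

Schoenfeld, D. (1982). Partial residuals for the proportional hazards regression model. *Biometrika* 69, 239–241.

Tian, L., Zucker, D. and Wei, L. J. (2005). On the Cox model with time-varying regression coefficients. *Journal of the American Statistical Association* 100, 172–183.

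Waterman, R. P. and Lindsay, B. G. (1996). Projected score methods for approximating conditional scores. *Biometrika* 83, 1–13.

Winnett, A. and Sasieni, P. (2003). Iterated residuals and time-varying covariate effects in Cox regression. *Journal of the Royal Statistical Society B* 65, 473–488.

Xu, R. and O'Quigley, J. (2000). Estimating average regression effect under non-proportional hazards. *Biostatistics* 1, 423–439.
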